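\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem{Problem}{Problem}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\s}{{\mathbb{S}}}
\newcommand{\vep}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title[Minimal flows on open manifolds]{On the existence of minimal flows\\ on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cylindrical transformations and their suspensions are never minimal. We ask when it is the phase space itself that excludes minimality. We prove that an open manifold of dimension at least six, with finitely generated fundamental group, carries a smooth flow with all orbits dense if and only if some hypersurface cuts it into two pieces, each of which is a compact manifold with a closed part of the boundary removed. In particular, in these dimensions the interior of every compact connected manifold with non-empty boundary carries a minimal flow and a minimal diffeomorphism. The condition is necessary in all dimensions, and it can fail. We exhibit simply connected open manifolds without continuous minimal flows and, in each dimension $n\geq3$, an open manifold without minimal homeomorphisms.
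\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be an open manifold, that is, a connected non-compact manifold without boundary. A flow $(\phi_t)_{t\in\R}$ on $M$, or a homeomorphism of $M$, is \emph{minimal} if each of its orbits is dense. Orbits are two-sided, because on a non-compact manifold the forward semi-orbits cannot all be dense (see \cite{Ber}). Unless stated otherwise, manifolds, maps and flows are of class $C^\infty$.

Classical transitive systems on open manifolds are found among the cylindrical transformations
\[T_\va(x,t)=(x+\alpha,t+\va(x)),\qquad (x,t)\in\T^d\times\R,\]
and their suspensions on $\T^{d+1}\times\R$. It goes back to Besicovitch \cite{Be} that none of them is minimal. Fr\k{a}czek and Lema\'nczyk \cite{Fr-Le} showed that in the transitive case even the closed orbits can fill a set of large Hausdorff dimension. For $d=1$ the failure of minimality is a property of the phase space: by Le Calvez and Yoccoz \cite{LeC-Yo}, no finitely punctured $2$-sphere has a minimal homeomorphism. This leads to the question of which open manifolds carry minimal systems at all. It is a part of Gottschalk's program of describing the spaces which are minimal sets \cite{Go}, and for Euclidean spaces it was raised by Ulam \cite[Problem 115]{Scot}. For flows on orientable surfaces the answer is known.

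\begin{Prop}[Beni\`ere \cite{Ben}]\label{ben}
An orientable open surface carries a minimal flow if and only if it does not embed in the plane.
\end{Prop}

\noindent Non-orientable surfaces of finite genus are treated in \cite{Es-Pe-So}. In higher dimensions the published results that we know of are sparse. One obtains examples by stopping a minimal flow on a closed manifold at suitable points and deleting these points (see \cite{Ox}, \cite{Pr}). In the negative direction, $\R^3$ has no orientation-reversing minimal homeomorphism \cite{He-LeC-Ru}.

In this paper we answer the question for flows on manifolds of dimension at least six with finitely generated fundamental group. A \emph{missing boundary manifold} (cf.\ \cite{Tu}) is a manifold diffeomorphic to $L\setminus E$, where $L$ is a compact manifold, possibly disconnected or empty, and $E$ is a closed subset of $\partial L$. We say that $M$ \emph{splits} if
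\begin{equation}\label{split}
M=P_+\cup P_-,\qquad P_+\cap P_-=\partial P_+=\partial P_-=:\Sigma,
\end{equation}
where $P_\pm$ are closed in $M$ and are missing boundary submanifolds of codimension zero. Our main result, Theorem~\ref{main}, says that \emph{an open manifold of dimension $n\geq6$ with finitely generated fundamental group carries a minimal flow if and only if it splits.} Equivalently, it carries a minimal flow as soon as it carries some flow all of whose orbits meet one compact set.

Thus the only obstruction lies at infinity. The interior of a compact manifold always splits, so in these dimensions neither the Euler characteristic nor the number of ends plays any role. Many manifolds of infinite topological type split as well, for instance the complement in $\s^n$ of a Cantor subset of the equator. For $d\geq5$ we obtain minimal flows and minimal diffeomorphisms of the cylinder $\T^d\times\R$; see Section~\ref{secmain}. For these $d$ the non-minimality of $T_\va$ is therefore due only to its skew product form.

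In Section~\ref{secobs} we show that the obstruction is real. A continuous minimal flow forces the cup products of cohomology classes supported near infinity to vanish. This gives open manifolds without minimal flows, and open manifolds of every dimension $n\geq3$ without minimal homeomorphisms. In Section~\ref{secsplit} we prove, in all dimensions, that a manifold with a smooth minimal flow splits.

The converse occupies Sections~\ref{secmodel} and~\ref{secconstr}. As in the method of Anosov and Katok \cite{An-Ka} and of Fathi and Herman \cite{Fa-He}, the minimal flow is a limit of conjugates of simple flows. In contrast with that method, we need no group action on $M$ and we make no small perturbations. We conjugate one fixed flow, called a model, in which every orbit accumulates on a compact connected family of quasi-periodic tori and cylinders joining them. Each conjugation leaves the vector field unchanged on a large compact set and drags all these tori through a prescribed open set. This is done in Section~\ref{secmodel}. In Section~\ref{secconstr} we build a model on a split manifold, using Morse theory and the mirror-symmetric plugs of Wilson \cite{Wi}. The cases which our method does not reach are listed in Appendix~\ref{secopen}.

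\section{An obstruction at infinity}\label{secobs}
In this section manifolds and flows are only assumed to be topological.

\begin{Prop}\label{cat}
Suppose that $M$ has a continuous flow all of whose orbits meet one compact set. Then there exist a compact set $L$ and open sets $O_+,O_-$ covering $M$ such that both inclusions $O_\pm\to M$ are homotopic to maps into $L$. In particular, if two cohomology classes $a,b$ of $M$, with coefficients in any ring, vanish on $L$, then $a\smile b=0$.
\end{Prop}

\begin{proof}
Let $\rho\geq0$ be a continuous compactly supported function which is positive somewhere on each orbit. Set
\[u_\pm(x)=\int_0^\infty e^{-t}\rho(\phi_{\pm t}x)\,dt.\]
These functions are continuous, they tend to zero at infinity, and $u_++u_->0$. If $\phi_tx\notin\supp\rho$ for $0\leq t<s$ then
\begin{equation}\label{expo}
u_\pm(\phi_sx)=e^{\pm s}u_\pm(x).
\end{equation}
Choose $c>0$ with $u_++u_->3c$ on $\supp\rho$, and put
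\[O_\pm=\{2u_\pm>u_\mp\},\qquad L=\{u_+\geq c\}\cup\{u_-\geq c\}.\]
For $x\in O_+$ let $\tau(x)=\max(0,\log(c/u_+(x)))$. Suppose that $\tau(x)>0$ and that $s\in[0,\tau(x)]$ is the first time at which $\phi_sx\in\supp\rho$. Then (\ref{expo}) gives $(u_++u_-)(\phi_sx)\leq3e^su_+(x)\leq3c$, which is impossible. Hence $u_+(\phi_{\tau(x)}x)\geq c$ for all $x\in O_+$, and $(x,s)\mapsto\phi_{s\tau(x)}x$, $s\in[0,1]$, is the required homotopy. The set $O_-$ is treated in the same way.

The last assertion is the usual Lusternik--Schnirelmann argument. The class $a$ lifts to $H^*(M,O_+)$ and $b$ lifts to $H^*(M,O_-)$, so their product lifts to $H^*(M,M)=0$.
\end{proof}

\begin{Th}\label{none}
{\rm(i)} For every $n\geq6$ there is a simply connected open $n$-manifold which has no continuous minimal flow.

{\rm(ii)} For every $n\geq3$ there is an open $n$-manifold which has no minimal homeomorphism.
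\end{Th}

\begin{proof}
(i) Let $M_0$ be the connected sum of $\R^6$ with copies of $\C P^3$ attached at an infinite closed discrete set of points, and let $M=M_0\times\R^{n-6}$. Let $a_i\in H^2(M;\Z)$ be the pull-back of a generator under the collapse onto the $i$-th copy. Then $a_i^2\neq0$, since the $i$-th summand contains $\C P^2$. On the other hand, $a_i$ vanishes on any given compact set when $i$ is large. Now apply Proposition~\ref{cat}.

(ii) Let $M_0$ be the connected sum of $\R^3$ with the lens spaces $L(2p,1)$, one for each odd prime $p$, and let $M=M_0\times\R^{n-3}$. Then $\pi_1(M)$ is the free product of the groups $\Z/2p$. Let $a_p:\pi_1(M)\to\Z/2$ be non-trivial on $\Z/2p$ and trivial on the other factors. It does not lift to $\Z/4$, so its Bockstein $a_p^2\in H^2(M;\Z/2)$ is non-zero. Each element of order $2p$ in $\pi_1(M)$ is conjugate to a generator of $\Z/2p$. Therefore every automorphism of $\pi_1(M)$ preserves every $a_p$.

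Suppose that $f$ is a minimal homeomorphism of $M$. Its suspension is a minimal flow on the mapping torus $M_f$. Extend $a_p$ to a homomorphism $\widetilde a_p$ on $\pi_1(M_f)=\pi_1(M)\rtimes\Z$ which is zero on $\Z$. Every element of this group is killed by all but finitely many $\widetilde a_p$. The first homology of a compact subset of $M_f$ has finitely generated image in $H_1(M_f)$, so $\widetilde a_p$ vanishes on that subset for large $p$. By Proposition~\ref{cat}, $\widetilde a_p^2=0$ for large $p$. Restricting to $M$ we get $a_p^2=0$, a contradiction.
\end{proof}

\section{Splittings}\label{secsplit}
For smooth flows Proposition~\ref{cat} has the following geometric form.

\begin{Prop}\label{nec}
If $M$ has a flow all of whose orbits meet one compact set, then $M$ splits.
\end{Prop}

\begin{proof}
Let $X$ generate the flow, and let $\rho\geq0$ be a smooth compactly supported function which is positive somewhere on each orbit. Set
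\[u_\pm(x)=\sum_{j=1}^\infty\vep_j\int_0^j(j-t)\rho(\phi_{\pm t}x)\,dt.\]
Each term is smooth and has compact support. If the numbers $\vep_j>0$ decrease fast enough then $u_\pm$ are smooth and tend to zero at infinity. Moreover $u_++u_->0$. Outside $\supp\rho$ we have $\pm Xu_\pm=\sum_j\vep_j\int_0^j\rho\circ\phi_{\pm t}\,dt$, and so
\begin{equation}\label{mono}
\pm Xu_\pm\geq0\text{ outside }\supp\rho,\text{ with equality only where }u_\pm=0.
\end{equation}
Multiplying $u_-$ by a positive constant, we may assume that $1$ is a regular value of $u_+/u_-$ on $\{u_->0\}$. Then $P_\pm=\{u_\pm\geq u_\mp\}$ are submanifolds satisfying (\ref{split}). By symmetry, it is enough to show that $P_+$ is a missing boundary manifold.

The function $u=u_+$ is positive on $P_+$. Let $c>0$ be a regular value of $u|_\Sigma$ so small that $Q=P_+\cap\{u\leq c\}$ misses $\supp\rho$. By (\ref{mono}), $Xu>0$ on $Q$, and $X$ points into $P_+$ along $\Sigma\cap Q$. Hence every point of $Q$ flows inside $Q$ to the compact manifold $B=P_+\cap\{u=c\}$. The backward orbit of $b\in B$ either meets $\Sigma$ transversally, first at a level $u=\lambda(b)>0$, or stays in $Q$ with $u\to0$. In the second case we put $\lambda(b)=0$. Thus
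\[Q=\{(b,u)\in B\times(0,c]:\ u\geq\lambda(b)\}.\]
The function $\lambda$ is continuous, and it is smooth on $\{\lambda>0\}$.

Let $(m_k)_{k\geq0}$ be a locally finite partition of unity on $Q$ with compact supports and with $m_0=1$ on $\{u\geq c/2\}$. The integral of $m_k$ over the fibre above $b$ is a smooth function of $b$. So if $\delta_k>0$ decrease fast enough then the positive function $m=m_0+\sum_{k\geq1}\delta_km_k$ also has a finite and smooth fibre integral $I(b)$. The map
\[(b,u)\mapsto\Big(b,\ c-\int_u^cm(b,v)\,dv\Big)\]
is the identity on $\{u\geq c/2\}$. It is a diffeomorphism of $Q$ onto the compact set $Q'=\{(b,u):c-I(b)\leq u\leq c\}$ with the closed subset $\{(b,c-I(b)):\lambda(b)=0\}$ removed. Consequently, $P_+$ is diffeomorphic to the compact manifold $(P_+\cap\{u\geq c\})\cup Q'$ minus a closed subset of its boundary.
\end{proof}

To go in the opposite direction we will need a splitting of a special form. The next lemma, proved in Appendix~\ref{secnorm}, is the only place where the assumption on the fundamental group is used.

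\begin{Lemma}\label{norm}
Let $M$ be an open manifold of dimension $n\geq3$ with finitely generated fundamental group. If $M$ splits then it has a splitting with $P_\pm=L_\pm\setminus E_\pm$ such that $L_\pm$, $\partial L_\pm$ and $\Sigma$ are connected and non-empty, and $\Sigma$ is dense in both $\partial L_+$ and $\partial L_-$.
\end{Lemma}

\section{Models and barriers}\label{secmodel}
From now on $M$ is an open manifold of dimension $n\geq6$. Fix $\omega\in\R^2$ with rationally independent coordinates. We call points of $\T^2$ \emph{independent} if they lie on pairwise different orbits of the flow $\theta\mapsto\theta+t\omega$.

Let $X$ be a complete vector field on $M$ with flow $(\phi_t)$. Suppose that we are given a compact connected metric space $Y$ with a continuous flow $(g_t)$, closed invariant sets $Y_1,\ldots,Y_m$ covering $Y$, and a continuous injection $\iota:\T^2\times Y\to M$ such that
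\begin{equation}\label{prod}
\phi_t\,\iota(\theta,y)=\iota(\theta+t\omega,g_ty).
\end{equation}
Put $S=\iota(\T^2\times Y)$. We call $\theta$ the \emph{phase} of the point $\iota(\theta,y)$, and we call $\iota(\{\theta\}\times Y_j)$ a \emph{slice}. A \emph{barrier} is a set
\[\Gamma=\bigcup_{j=1}^m\iota(\{\theta_j\}\times Y_j)\quad\text{with }\theta_1,\ldots,\theta_m\text{ independent}.\]
We say that $X$, together with these data, is a \emph{model} if the following hold.
\begin{itemize}
\item[(M1)] Every slice is a smoothly embedded closed disc of dimension at most $n-3$, nowhere tangent to $X$.
\item[(M2)] The closure of every orbit meets $S$.
\item[(M3)] There is a connected, dense, open, invariant set $\Omega$ which meets $S$, contains no fixed or periodic point, and has the following property. If $x\in\Omega$ and $O$ is an open set containing a barrier, then $x$ has a neighborhood $I$ for which $\{t\in\R:\phi_t(I)\subset O\}$ is unbounded above and below.
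\end{itemize}
If $H$ is a diffeomorphism of $M$ then the pull-back $H^*X$ of a model is a model, with $\iota$ replaced by $H^{-1}\circ\iota$.

The first lemma produces conjugations which do not change $X$ on a given compact set.

\begin{Lemma}\label{tower}
Let $C\subset M$ be compact. Let $W$ be a hypersurface transverse to $X$ such that $(w,t)\mapsto\phi_tw$ is injective on $W\times(-b,b)$. For $1\leq i\leq r$ let $\sigma_i$ be a diffeomorphism of $W$ which is isotopic to the identity through diffeomorphisms supported in a compact set $K_i\subset W$. Suppose that there are times
\[-b<t_r^-<\ldots<t_1^-<0<t_1^+<\ldots<t_r^+<b\quad\text{with}\quad\phi_{t_i^\pm}(K_i)\cap C=\emptyset.\]
Then there is a diffeomorphism $H$ of $M$, supported in $\phi_{(-b,b)}(W)$, such that $H|_W=\sigma_r\circ\ldots\circ\sigma_1$ and $H^*X=X$ on $C$.
\end{Lemma}

\begin{proof}
Take disjoint short closed intervals $J_i^\pm\subset(-b,b)\setminus\{0\}$ around $t_i^\pm$ such that $\phi_t(K_i)\cap C=\emptyset$ for $t\in J_i^\pm$. We define a smooth family $(h_t)$ of diffeomorphisms of $W$, starting from $h_0=\sigma_r\circ\ldots\circ\sigma_1$. It is locally constant outside these intervals. When $t$ crosses $J_i^\pm$ moving away from $0$, we let $h_t=\sigma_r\circ\ldots\circ\sigma_{i+1}\circ\sigma_{i,t}$, where $\sigma_{i,t}$ runs through the given isotopy from $\sigma_i$ to the identity. Then $h_t$ is the identity near $t=\pm b$. So the formula $H(\phi_tw)=\phi_t(h_tw)$, extended by the identity, defines a diffeomorphism of $M$. If $\phi_tw\in C$ then either $t$ lies in none of the intervals, or $t\in J_i^\pm$ and $w\notin K_i$. In both cases $\partial_th_t(w)=0$, which means that $H^*X=X$ at $\phi_tw$.
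\end{proof}

\begin{Remark}\label{thin}
Let $\Delta$ be an embedded closed disc of dimension less than $n-1$, nowhere tangent to $X$, such that $(w,t)\mapsto\phi_tw$ is injective on $\Delta\times\R$. Then $\Delta$ lies in a hypersurface transverse to $X$. An immersion which is injective on a compact set is injective near it. Hence, for any given $b$, every sufficiently small neighborhood $W$ of $\Delta$ in this hypersurface satisfies the injectivity assumption of Lemma~\ref{tower}. Moreover, if $W$ is small enough then $\phi_{(-b,b)}(W)$ misses any given closed set disjoint from $\phi_{[-b,b]}(\Delta)$.
\end{Remark}

\begin{Lemma}\label{capture}
Let $X$ be a model, $\Gamma$ a barrier, $C$ a compact set disjoint from $\Gamma$, and $U$ a non-empty open set. Then there is a model which equals $X$ on $C$, for which $\Gamma$ is still a barrier, and which also has a barrier contained in $U$.
\end{Lemma}

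\begin{proof}
We replace $X$ finitely many times by $H^*X$, where $H$ is given by Lemma~\ref{tower} and is the identity on $\Gamma$. Such a replacement keeps $X|_C$, and $\Gamma$ remains a barrier. Put $O=M\setminus C$.

\emph{Step 1. We make $U$ meet $S$.} The set $S\cap\Omega$ is open in $S$, so it contains a point $z$ whose phase is independent of the phases of $\Gamma$. By (M1), the orbits through $\Gamma\cup\{z\}$ fill a countable union of submanifolds of codimension at least two. Choose $x\in U\cap\Omega$ outside this union, and join $x$ to $z$ by an embedded arc $\beta:[0,1]\to\Omega$. By general position we may assume that $\beta$ is nowhere tangent to $X$, meets no orbit twice, and meets no orbit through $\Gamma$. Indeed, the three possible failures have codimensions $n-1$, $n$ and at least $3$, while they depend on $1$, $3$ and $2$ parameters respectively.

By (M3) there is a partition $0=s_0<\ldots<s_r=1$ such that each arc $\beta_i=\beta([s_{i-1},s_i])$ satisfies $\phi_t(\beta_i)\subset O$ for a set of $t$ unbounded above and below. So we can select times $t_i^\pm$, ordered as in Lemma~\ref{tower}, with $\phi_{t_i^\pm}(\beta_i)\subset O$. Fix $b>\max|t_r^\pm|$. By Remark~\ref{thin} choose $W\supset\beta$ such that $\phi_{(-b,b)}(W)$ misses $\Gamma$. Let $\sigma_i$ move $\beta(s_{i-1})$ to $\beta(s_i)$ by an isotopy of $W$ supported in a small neighborhood of $\beta_i$. Lemma~\ref{tower} gives $H$ with $H(x)=z$. Hence $U$ meets $H^{-1}(S)$.

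\emph{Step 2. We put slices into $U$.} Now $U$ meets $\iota(\T^2\times Y_j)$ for some $j$. As $Y$ is connected, we can renumber so that $j=1$ and each further $Y_j$ meets $Y_1\cup\ldots\cup Y_{j-1}$. Suppose that $U$ already contains slices $\iota(\{\theta_i'\}\times Y_i)$ for $i<j$. Then $U$ meets $\iota(\T^2\times Y_j)$. Since $U$ is open, it meets a slice $\Delta=\iota(\{\theta_j'\}\times Y_j)$ with $\theta_j'$ independent of the phases $\theta_1,\ldots,\theta_m$ of $\Gamma$ and of $\theta_1',\ldots,\theta_{j-1}'$.

By (\ref{prod}), $\phi_t(\Delta)=\iota(\{\theta_j'+t\omega\}\times Y_j)$. These sets are pairwise disjoint, and they miss $\Gamma$ and the earlier slices. They are contained in $O$ whenever $\theta_j'+t\omega$ is close to $\theta_j$, which happens at some times $t^-<0<t^+$. Fix $b>\max|t^\pm|$. Choose $W\supset\Delta$ so thin that $\phi_{t^\pm}(W)\subset O$ and that $\phi_{(-b,b)}(W)$ misses $\Gamma$ and the earlier slices. The disc $\Delta$ can be shrunk into $U\cap W$ by a compactly supported isotopy of $W$. Let $\sigma$ be the inverse of its final map, and apply Lemma~\ref{tower} with $r=1$. Then $H^{-1}(\Delta)\subset U$, while $\Gamma$ and the earlier slices are not moved. After $m$ steps $U$ contains a barrier.
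\end{proof}

\begin{Prop}\label{limit}
If $M$ has a model then it has a minimal flow.
\end{Prop}

\begin{proof}
Let $(U_k)$ be a sequence of non-empty open sets in which each member of a countable base occurs infinitely often. We construct models $X_k$ with barriers $\Gamma_k$, and compact sets $C_k$ disjoint from $\Gamma_k$. Start with any model, any barrier and $C_1=\emptyset$.

Given $X_k,\Gamma_k,C_k$, choose a compact set $K_k$ whose interior contains $C_k$ and the $k$-th term of a fixed compact exhaustion of $M$. Apply Lemma~\ref{capture} with $C=C_k$ and $U=M\setminus K_k$; the latter set is non-empty because $M$ is not compact. We get a model which equals $X_k$ on $C_k$ and has a barrier $\Gamma_{k+1}$ disjoint from $K_k$. Apply the lemma again, now with $\Gamma=\Gamma_{k+1}$, $C=K_k$ and $U=U_k$. We get a model $X_{k+1}$, equal to $X_k$ on $C_k$, which has the barrier $\Gamma_{k+1}$ and another barrier inside $U_k$. Let $S$ and $\phi_t$ refer to this model.

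We claim that every $x\in K_k$ is joined to $U_k$ by an orbit segment which misses $\Gamma_{k+1}$. By (\ref{prod}) and the minimality of the linear flow, every non-empty compact invariant subset of $S$ meets every barrier, and hence it meets $U_k$. If $x\notin S$ then the orbit of $x$ misses $\Gamma_{k+1}$. By (M2) its closure contains such a subset, so the orbit meets $U_k$. If $x\in S$ then, by independence of the phases, its orbit meets $\Gamma_{k+1}$ at most once, and not at $x$. So one of its semi-orbits misses $\Gamma_{k+1}$. The limit set of this semi-orbit is a non-empty compact invariant subset of $S$, and the claim follows.

By compactness, $K_k$ is covered by finitely many compact sets $I$, each with a time $t_I$ such that $\phi_{t_I}(I)\subset U_k$ and such that the set $\{\phi_{st_I}x:x\in I,\ 0\leq s\leq1\}$ misses $\Gamma_{k+1}$. Let $C_{k+1}$ be the union of these sets. This completes the induction.

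The sets $C_k$ increase and their interiors cover $M$. So there is a smooth vector field $X_\infty$ equal to $X_k$ on $C_k$ for all $k$. Its integral curve through any point of $K_k$ meets $U_k$. Hence all its integral curves are dense. Multiplying $X_\infty$ by a suitable positive function, we make it complete.
\end{proof}

\section{Construction}\label{secconstr}
The aim of this section is to construct a model on a manifold with a splitting as in Lemma~\ref{norm}. We use elementary Morse theory as in \cite{Mi}. We also use the disc theorem \cite{Pa}, \cite{Hi}: two embeddings of a closed ball of full dimension into a connected manifold differ by a compactly supported ambient isotopy, possibly after a reflection of the ball.

\begin{Notation}
We write $D^k$ for the closed unit ball of $\R^k$, and $D=D^{n-3}$. Fix a thickened torus of revolution $\T^2\times[-2,2]$ in $\Int D^3$. Since $D\subset D^{n-4}\times[-1,1]$, this gives an inclusion
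\[\T^2\times D\subset D^{n-4}\times D^3.\]
The half-turn of $D^3$ about an axis in the equatorial plane of the torus induces a diffeomorphism $J$ of $D^{n-4}\times D^3$ such that $J(\theta,y)=(-\theta,y)$ on $\T^2\times D$.

Let $F$ be a compact connected surface with non-empty boundary, and let $\widehat F=F\cup(\partial F\times[0,\infty))$, with a metric which is a product on the collar. Let $h_0\geq0$ be a smooth proper function on $\widehat F$ which vanishes on $F$ and which, outside $F$, is a function of the collar coordinate with positive derivative. On $\widehat F\times\R^{n-4}$ put
\[h(x,v)=h_0(x)+|v|^2,\qquad N=\{h\leq1\},\qquad\xi=-\nabla h.\]
Then $N$ is $F\times D^{n-4}$ with rounded corners, and $\xi$ points inward along $\partial N$. As $t\to+\infty$, the flow of $\xi$ converges uniformly to a continuous retraction of $N$ onto $F=F\times\{0\}$. The trajectories which start in $F\times\s^{n-5}\subset\partial N$ are radial segments.
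\end{Notation}

\begin{Lemma}\label{handles}
Let $L$ be a compact connected $n$-manifold with connected non-empty boundary, and let $e_0,e_1:D^{n-4}\times D^3\to\partial L$ be disjoint embeddings. Then, for some $F$, there exist an embedding of $\T^2\times N$ in $\Int L$, a Morse function $f$ on the cobordism $Z=L\setminus\Int(\T^2\times N)$ from $\T^2\times\partial N$ to $\partial L$, and a descending gradient-like field for $f$, such that:
\begin{itemize}
\item[(i)] the critical points have distinct values and have indices between $2$ and $n-1$, and all regular levels are connected;
\item[(ii)] for $(\theta,y)\in\T^2\times D$ the trajectory of $e_i(\theta,y)$ ends at a point $(\theta,\nu_i(y))$ of $\T^2\times\partial N$ with $\nu_i(y)\in F\times\s^{n-5}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Take a handle decomposition of $L$ with one $0$-handle and no $n$-handle. The union $L'$ of the handles of index at most one is diffeomorphic to $Q\times D^3$, where $Q=F\times D^{n-5}$ and $F$ is a disc with bands, some of them possibly twisted. Here and below corners are rounded. Inside $L'$ lies $Q\times\T^2\times[-2,2]=\T^2\times N$. The ball $D^3$ is obtained from $\T^2\times[-2,2]$ by attaching two $2$-handles and one $3$-handle. Multiplying them by the $0$-handle and the $1$-handles of $Q$, we see that $L'$ is obtained from $\T^2\times N$ by attaching handles of indices $2$, $3$ and $4$. These handles miss $\partial Q\times\T^2\times[-1,1]$.

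Two disjoint discs $D^{n-4}\subset\partial Q$ give two balls $D^{n-4}\times D^3\subset\partial L'$, and the subsets $\T^2\times D$ of these balls lie in $\T^2\times\partial N$. The attaching spheres of the remaining handles of $L$ have positive codimension, so we may assume that these handles miss both balls. Thus $L$ is obtained from $\T^2\times N$ by handles of indices $2,\ldots,n-1$ which miss both copies of $\T^2\times D$, and both balls lie in $\partial L$. Insert a collar, and take a Morse function with distinct critical values and a gradient-like field associated with this decomposition. By the disc theorem, a diffeomorphism of $L$ carries the two balls to $e_0$ and $e_1$, up to reflections of $D^{n-4}$; these do not affect $\theta$. Changing the embedding of $\T^2\times N$ by a diffeomorphism of $N$, we move the two discs $\nu_i(D)$ into $F\times\s^{n-5}$. This gives (ii).

Passing upward through a critical point of index $2,\ldots,n-1$ cannot decrease the number of components of the level. As $\partial L$ is connected, so is every regular level.
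\end{proof}

\begin{Prop}\label{model}
If $M$ has a splitting as in Lemma~\ref{norm} then $M$ has a model.
\end{Prop}

\begin{proof}
\emph{Step 1. A gradient-like field.} Choose disjoint embeddings $e_0,e_1$ of $D^{n-4}\times D^3$ in $\Sigma$. Apply Lemma~\ref{handles} to $L_-$ with $(e_0,e_1)$ and to $L_+$ with $(e_0,e_1\circ J)$, and mark the resulting objects with subscripts $\pm$. On $L_+$ let $X_0$ be the descending field on $Z_+$ and the field $(0,\xi_+)$ on $\T^2\times N_+$. On $L_-$ take the negatives of the analogous fields. We glue along $\Sigma$ and $\T^2\times\partial N_\pm$ using the collars given by these fields, which does not change the diffeomorphism type of $M$. Then $X_0$ is a smooth, possibly incomplete, vector field on $M$ which crosses $\Sigma$ from $P_-$ to $P_+$.

Let $B_+$ be the set of points whose forward orbit enters $\T^2\times N_+$, and let $B_-$ be the set of points whose backward orbit enters $\T^2\times N_-$. Both sets are open and invariant. The stable and unstable manifolds of the critical points have positive codimension, and $E_\pm$ is nowhere dense in $\partial L_\pm$. Hence $B_+\cap B_-$ is dense. The set $\Sigma\setminus(B_+\cap B_-)$ is the trace of the stable manifolds of the critical points of $f_+$ and of the unstable manifolds of those of $f_-$. Since all indices are at least $2$, it is a finite union of submanifolds of codimension at least two in $\Sigma$.

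Let $p$ be a critical point of $f_+$, and let $\Lambda_p$ be a regular level slightly above $p$. The stable manifold of $p$ meets $\Lambda_p$ in a non-empty sphere of dimension at most $n-3$. The set $B_-\cap\Lambda_p$ is open and dense in $\Lambda_p$. So after a small perturbation of the gradient-like field just below $\Lambda_p$, supported near this sphere, some point $x_p$ of the sphere belongs to $B_-$. We treat the critical points of $f_-$ in the same way, with time reversed and with $B_+$ in place of $B_-$. These conditions are open, so they can be achieved for all critical points in turn, without affecting Lemma~\ref{handles}(ii).

Let $\gamma_p$ be the orbit of $x_p$. Let $\Delta_p$ be the closed disc obtained from the sphere by deleting a small open disc around $x_p$ which lies in $B_-$ (in $B_+$ if $p\in L_-$). If the sphere is $\s^0$ then $\Delta_p$ is a point. An orbit meeting $\Int L_+$ either lies in $B_+$, or converges to a critical point of $f_+$; the situation in $L_-$ is symmetric. Therefore
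\begin{equation}\label{alt}
\begin{array}{c}
\text{every $X_0$-orbit other than a critical point of $f_\pm$}\\
\text{lies in $B_+\cup B_-$ or meets one of the discs $\Delta_p$.}
\end{array}
\end{equation}

\emph{Step 2. Tubes.} Let $\cT_0$ be the union of the orbits through $e_0(\T^2\times D)$. Choose disjoint closed balls in $D$, one for each critical point $p$, and let $\cT_p$ be the union of the orbits through the image under $e_1$ of the product of $\T^2$ with the $p$-th ball. We call these sets \emph{tubes}. They are pairwise disjoint and lie in $B_+\cap B_-$. After rescaling the balls, every tube has coordinates $(\theta,y,s)\in\T^2\times D\times\R$, where $s$ is the time counted from $\Sigma$. The part $|y|\leq1/4$ is called the \emph{thin tube}, and the part $y=0$ is called the \emph{axis}.

By a time change inside $Z_\pm$ we may assume that each tube crosses each of the hypersurfaces $\T^2\times\partial N_\pm$ and $\Lambda_p$ at a constant value of $s$. Then translations of $\theta$ in a tube agree with translations of the first factor of $\T^2\times N_-$. The same holds for $\cT_0$ and $\T^2\times N_+$. Because of $J$, the torus coordinate of $\T^2\times N_+$ equals $-\theta$ on each $\cT_p$.

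Put
\[D'=\{y\in\R^{n-5}\times\{0\}:|y|\leq3/4\}\subset D.\]
For each $p$ we now find an embedding $v_p:\T^2\times D\to\Lambda_p$ such that:
\begin{itemize}
\item[(a)] for $|y|\leq1/4$ it coincides with the parametrization of $\cT_p\cap\Lambda_p$ by $(\theta,y)$;
\item[(b)] its image misses the other tubes and all the orbits $\gamma_q$;
\item[(c)] $\Delta_p\subset v_p(\T^2\times D')$.
\end{itemize}
Start with the parametrization of $\cT_p\cap\Lambda_p$. Let $\Lambda'$ be the complement in $\Lambda_p$ of the thin part of $\cT_p$, of the other tubes, and of the orbits $\gamma_q$. We have deleted finitely many points and tubular neighborhoods of tori of codimension at least three, so $\Lambda'$ is connected. It contains $\Delta_p$. As $n\geq6$, it also contains a point of $\T^2\times D'$ with $|y|=1/2$. In a small ball around this point, $\T^2\times D'$ is a flat $(n-3)$-disc. Likewise $\Delta_p$ has a ball neighborhood in $\Lambda'$ in which it is contained in a flat $(n-3)$-disc. By the disc theorem, a compactly supported diffeomorphism of $\Lambda'$ takes the first pair to the second. Composing with it we obtain $v_p$.

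\emph{Step 3. Rotation and plugs.} We modify $X_0$ in three ways. Below $\omega$ also denotes the constant vector field in the direction of the torus.

First, on $\T^2\times N_\pm$ we add $\chi(h)\omega$, where $\chi=1$ on $[0,1/2]$ and $\chi=0$ near $1$.

Secondly, we insert Wilson's plugs \cite{Wi}. Flowing the image of $v_p$ for times $\vep r$, $|r|\leq2$, with a small $\vep>0$, we get pairwise disjoint boxes in $\Int Z_\pm$ with coordinates $(\theta,y,r)\in\T^2\times D\times[-2,2]$. In each box we replace $X_0$ by
\[a(y,r)X_0+b(y,r)\omega.\]
Here $a\geq0$ is even in $r$ and vanishes exactly on $D'\times\{\pm1\}$, while $b$ is odd in $r$ and equals $1$ near $D'\times\{-1\}$. Near the boundary of the box $a=1$ and $b=0$. Call $\T^2\times D'\times[-2,2]$ the \emph{trap}. An orbit which meets the trap accumulates on $\T^2\times D'\times\{\pm1\}$. Since $b/a$ is odd in $r$, an orbit which enters at $(\theta,y,-2)$ with $y\notin D'$ leaves at $(\theta,y,2)$.

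Thirdly, in each thin tube we add a field $\psi(y)c(s)\omega$. Here $\psi(0)=1$, $\psi$ is supported in $\{|y|<1/4\}$, and $c$ has compact support. In $\cT_0$ we choose $c$ so that $\dot\theta=\omega$ on the whole axis. In $\cT_p$ we take $c=0$ for $|r|\leq1$, and we choose it so that $\dot\theta=\omega$ on the axis before $r=-1$ and $\dot\theta=-\omega$ on the axis after $r=1$. This is possible because these velocities are already correct near $r=\pm1$ and, by Step~2, for large $|s|$.

Denote the new field by $X$. Suppose that an $X$-orbit misses the traps. If it lies outside the thin tubes then, away from the boxes and from $\T^2\times N_\pm$, it coincides with a single $X_0$-orbit, and this orbit misses the traps too. If it lies in a thin tube then $y$ is constant on it, and it runs from $\T^2\times N_-$ to $\T^2\times N_+$. Together with (\ref{alt}) and (c), this gives:
\begin{equation}\label{acc}
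\begin{array}{c}
\text{every $X$-orbit other than a critical point of $f_\pm$ accumulates}\\
\text{on $\T^2\times F_\pm$ or on $\T^2\times D'\times\{\pm1\}$ in some box.}
\end{array}
\end{equation}
Let $\Omega_1$ be the open set of points whose $X$-orbit runs from $\T^2\times N_-$ to $\T^2\times N_+$. By the same description, a point of $\Sigma$ belongs to $\Omega_1$ if and only if it lies in $B_+\cap B_-$ and its $X_0$-orbit misses the traps. The traps have codimension two. Hence $\Sigma\setminus\Omega_1$ is contained in a finite union of submanifolds of codimension at least two in $\Sigma$. Furthermore, $M\setminus\Omega_1$ consists of $\T^2\times F_\pm$, the orbits through the traps, the stable and unstable manifolds of the critical points, and the orbits which reach $E_\pm$. All these sets are of the first category, so $\Omega_1$ is dense.

\emph{Step 4. Removing the zeros.} The manifold $\Sigma$ is connected. It is not compact, for otherwise $E_\pm=\emptyset$ and $M$ would be compact. So we can choose disjoint properly embedded rays $\ell_p\subset\Sigma$ starting at the points $\gamma_p\cap\Sigma$. By general position we may assume that they miss the axes and that, apart from their initial points, they lie in $\Omega_1$.

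By (b), each $\gamma_p$ is unchanged between $\Sigma$ and $p$ and misses the traps. This part of $\gamma_p$, together with $p$, is a properly embedded smooth ray in $M\setminus\bigcup_q\ell_q$, since the trajectories converging to $p$ are radial in a Morse chart. Let $M'$ be the result of deleting first the rays $\ell_p$ and then these rays. Deleting a properly embedded ray does not change the diffeomorphism type of a manifold, as one sees in a tubular neighborhood of the ray. Hence $M'$ is diffeomorphic to $M$.

\emph{Step 5. Verification.} Let $S\subset M'$ be the union of $\T^2\times F_+$, $\T^2\times F_-$, the axis of $\cT_0$ and, for each $p$, the following two sets:
\begin{itemize}
\item $\T^2\times D'\times\{-1\}$, together with the part of the axis of $\cT_p$ before $r=-1$;
\item $\T^2\times D'\times\{1\}$, together with the part of the axis of $\cT_p$ after $r=1$.
\end{itemize}
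The set $S$ is compact, connected and invariant. Multiply $X$ by a positive function, equal to $1$ on $S$ and on $\T^2\times N_\pm$, so that it becomes complete on $M'$.

Define the phase to be $-\theta$ on the sets of the second kind, and to be the given torus coordinate on the rest of $S$. By Step~2 the phase is continuous, and by Step~3 its derivative along $X$ is $\omega$. So $S=\T^2\times Y$ and (\ref{prod}) holds. The space $Y$ consists of $F_+$ and $F_-$, an arc joining them, and copies of $D'$, each joined to $F_+$ or $F_-$ by an arc. As the sets $Y_j$ we take the closed arcs, the copies of $D'$, and finitely many smooth closed discs in $F_\pm$ which cover $F_\pm$. They are invariant, because the induced flow fixes every point of $F_\pm$ and of the copies of $D'$. The slices over the arcs are smooth up to their ends, since inside $N_\pm$ they are radial segments. The slices have dimensions $1$, $n-5$ and $2$, and the phase is constant on them. This proves (M1).

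An orbit in $M'$ is either a whole $X$-orbit of $M$, or a half of an orbit in $\Omega_1$, or the remaining half of some $\gamma_p$. In the first case it accumulates on $S$ by (\ref{acc}). In the other cases it accumulates on $\T^2\times F_+$ or $\T^2\times F_-$. This proves (M2).

Let $\Omega$ be $\Omega_1$ without the orbits through the rays $\ell_p$. It is open, dense and invariant. It contains the axis of $\cT_0$, and it has no fixed or periodic point. Each of its orbits crosses $\Sigma$, and $\Sigma\setminus\Omega$ lies in a finite union of submanifolds of codimension at least two. Hence $\Omega$ is connected.

Finally, let $x\in\Omega$ and let $O$ be an open set containing a barrier. For some $t_0$ we have $\phi_{t_0}x=(\theta,w)\in\T^2\times N_+$ with $h(w)<1/2$. On $\T^2\times\{h<1/2\}$ the forward flow is the product of the linear flow and the flow of $\xi_+$. Let $w_\infty\in F_+$ be the image of $w$ under the limit retraction. The barrier contains a point $(\theta_j,w_\infty)$, so $O$ contains a product neighborhood $O'\times O''$ of this point. If $I$ is a small neighborhood of $x$ then the second coordinate of $\phi_{t_0+t}(I)$ lies in $O''$ for all large $t$. The first coordinate lies in $O'$ whenever $\theta+t\omega$ is close enough to $\theta_j$, and this happens for arbitrarily large $t$. Negative times are handled in the same way in $\T^2\times N_-$. This proves (M3).
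\end{proof}

\section{Minimal flows and diffeomorphisms}\label{secmain}
We can now put the pieces together.

\begin{Th}\label{main}
Let $M$ be an open manifold of dimension $n\geq6$ with finitely generated fundamental group. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $M$ carries a minimal $C^\infty$ flow;
\item[(ii)] $M$ carries a $C^\infty$ flow all of whose orbits meet one compact set;
\item[(iii)] $M$ splits.
\end{itemize}
\end{Th}

\begin{proof}
Every orbit of a minimal flow meets any given closed ball, so (i) implies (ii). By Proposition~\ref{nec}, (ii) implies (iii). By Lemma~\ref{norm} and Propositions~\ref{model} and~\ref{limit}, (iii) implies (i).
\end{proof}

To pass to diffeomorphisms we check that the classical eigenfunction argument for compact spaces remains valid on open manifolds.

\begin{Lemma}\label{timet}
If $(\phi_t)$ is a minimal flow on a manifold $M$ of dimension at least two, then $\phi_\tau$ is minimal for almost every $\tau>0$.
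\end{Lemma}

\begin{proof}
Fix $x_0\in M$. Its orbit is dense and its compact orbit segments are nowhere dense. So there are times $t_j$ with $|t_j|\to\infty$ and $\phi_{t_j}x_0\to x_0$.

If $A$ is a non-empty closed set with $\phi_\tau(A)=A$, then $\phi_{[0,\tau]}(A)$ is closed and invariant under the flow, so it equals $M$. Thus every such $A$ meets the compact set $\phi_{[-\tau,0]}(x_0)$, and by Zorn's lemma there is a minimal one. For this $A$ the sets $\phi_s(A)$ are pairwise equal or disjoint, and $G=\{s:\phi_s(A)=A\}$ is a closed subgroup of $\R$ containing $\tau$. If $G=\R$ then $A=M$ and $\phi_\tau$ is minimal.

Otherwise $G=(\tau/k)\Z$ for some integer $k\geq1$. The formula $\chi(\phi_sx)=e^{2\pi iks/\tau}$, $x\in A$, then defines a function on $M$. It is continuous because $A\times[0,\tau]\to M$ is a proper surjection. Hence $e^{2\pi ikt_j/\tau}\to1$. By the Riemann--Lebesgue lemma, for each $k$ this holds only for a null set of $\tau$.
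\end{proof}

\begin{Cor}\label{examples}
Let $n\geq6$. Each of the following manifolds carries a minimal $C^\infty$ flow and a minimal $C^\infty$ diffeomorphism:
\begin{itemize}
\item[(i)] the interior of any compact connected $n$-manifold with non-empty boundary, in particular the cylinder $\T^{n-1}\times\R$;
\item[(ii)] $\s^n\setminus E$, where $E$ is any non-empty proper closed subset of the equator $\s^{n-1}$ such that $\s^{n-1}\setminus E$ has finitely many components.
\end{itemize}
\end{Cor}

\begin{proof}
In (i) take $P_+=M$ and $P_-=\emptyset$. In (ii) take the two closed hemispheres with $E$ removed; by van Kampen's theorem the fundamental group is free of finite rank. Now apply Theorem~\ref{main} and Lemma~\ref{timet}.
\end{proof}

\appendix
\section{Open problems}\label{secopen}
If $\pi_1(M)$ is not finitely generated then the hypersurface $\Sigma$ of a splitting has infinitely many components, and we cannot make the set $\Omega$ connected. By Proposition~\ref{ben}, such manifolds may still carry minimal flows.

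\begin{Problem}
Is Theorem~\ref{main} true without the assumption on the fundamental group?
\end{Problem}

The bound $n\geq6$ comes from Section~\ref{secconstr}. There the traps must have codimension two, while the disc $D'$ must have positive dimension. For $n=2$ the theorem is false, since the plane splits.

\begin{Problem}
Is Theorem~\ref{main} true for $n=3,4,5$?
\end{Problem}

For discrete time we have a sufficient condition and the examples of Theorem~\ref{none}(ii), but no characterization.

\begin{Problem}
Must an open manifold which carries a minimal diffeomorphism isotopic to the identity split?
\end{Problem}

\section{Normalization of splittings}\label{secnorm}
\begin{proof}[Proof of Lemma~\ref{norm}]
If one of the pieces is empty, transfer a small ball to it from the other. Consider the graph whose vertices are the components of $P_+$ and $P_-$, and whose edges are the components of $\Sigma$. It is connected and has finitely many vertices. There is a natural map from $M$ to this graph which is surjective on fundamental groups. Since $\pi_1(M)$ is finitely generated, the graph has finitely many edges.

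Suppose that $\Sigma$ is not connected. Then two of its components lie in the same component of one piece, say of $P_+$. Join them by a properly embedded arc in $P_+$, transfer a tubular neighborhood of the arc to $P_-$, and round the corners. This drills $L_+$ and adds a $1$-handle to $L_-$. So we still have a splitting, and $\Sigma$ has one component less. After finitely many steps $\Sigma$ is connected, and then so are $L_+$ and $L_-$.

Suppose next that a component $B$ of $\partial L_+$ is disjoint from $\Sigma$. Join $\Sigma$ to $B$ by a properly embedded arc in $L_+$, and transfer its tubular neighborhood $D^{n-1}\times[0,1]$ to $L_-$. The end disc which lay in $B$ becomes a part of $E_-$. We again have a splitting with connected $\Sigma$. The manifold $L_-$ keeps its diffeomorphism type, and $\partial L_+$ has one component less. Repeating this on both sides, we make $\partial L_\pm$ connected.

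It remains to prove the following. If $L$ is compact, $B=\partial L$ is connected and $\Sigma\subset B$ is open and non-empty, then $\Int L\cup\Sigma$ is diffeomorphic to $\Int L\cup\Sigma'$ for a dense open set $\Sigma'\subset B$. We use the construction of the lakes of Wada.

Let $(V_j)_{j\geq1}$ be a base of non-empty open subsets of $B$. We construct an isotopy $(h_t)_{t\geq0}$ of $B$, with $h_0$ the identity. Suppose that it is defined for $t\leq j-1$. Choose a non-empty compact set $K_j\subset\Sigma$ which contains the $j$-th term of a fixed compact exhaustion of $\Sigma$ and the points $x_1,\ldots,x_{j-1}$ selected earlier. If $h_{j-1}(\Sigma)$ meets $V_j$, let the isotopy be stationary on $[j-1,j]$. Otherwise take an arc from $V_j$ to $h_{j-1}(K_j)$, and stop it just before it first meets this set. Its end lies in $h_{j-1}(\Sigma\setminus K_j)$. During the time $[j-1,j]$ slide this end along the arc into $V_j$, without moving $h_{j-1}(K_j)$. In both cases select $x_j\in\Sigma$ with $h_j(x_j)\in V_j$.

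The isotopy is eventually stationary on each compact subset of $\Sigma$. Hence it converges on $\Sigma$ to an open embedding $h_\infty$, whose image $\Sigma'$ is dense. Let $B\times[0,1]$ be a collar of $B=B\times\{0\}$ in $L$. Let $t:(0,1]\to[0,\infty)$ be smooth, equal to zero near $1$, and such that $t(s)\to\infty$ as $s\to0$. Define
\[(x,s)\mapsto(h_{t(s)}(x),s)\ \text{ for }s>0,\qquad(x,0)\mapsto(h_\infty(x),0)\ \text{ for }x\in\Sigma,\]
and extend by the identity outside the collar. This map is a bijection of $\Int L\cup\Sigma$ onto $\Int L\cup\Sigma'$ and a local diffeomorphism at every point, so it is a diffeomorphism.
\end{proof}

\end{document}
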